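\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,array,hyperref}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fe}{\mathfrak{e}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Symmetry breaking at Type II singularities]{Symmetry breaking at Type II singularities of flows by powers of Gauss curvature}
\author{Claude}
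\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that translators without rotational symmetry occur as singularity models of closed convex hypersurfaces in $\R^{n+1}$ moving by the $\alpha$-th power of Gauss curvature, where $0<\alpha<\frac1{n+2}$. In $\R^3$, a long convex surface with $k$-fold dihedral symmetry develops a Type II singularity. Its tips converge to the bowl if $\alpha\ge k^{-2}$. If $\alpha<k^{-2}$, any monotone deviation from rotational symmetry, however small, makes them converge to a translator with $k$-fold symmetric blow-down. Hence each of the families of translating surfaces found by Choi, Choi and Kim contains a singularity model. In all dimensions, we show that every closed shrinker of the $\frac{\alpha}{1-\alpha}$-Gauss curvature flow in $\R^n$ which is stable under an irreducible symmetry group is the asymptotic level set of a singularity model.
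\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Closed convex hypersurfaces $M_t\subset\R^{n+1}$ form an $\alpha$-Gauss curvature flow ($\alpha$-GCF) if they move inward with normal speed $K^\alpha$, where $K$ is the Gauss curvature. We always assume that $M_0$ is smooth with $K>0$. The solution then keeps these properties and contracts to a point at a finite time $T$ \cite{Tso,Chow85}. Its final shape is a sphere if $\alpha>\frac1{n+2}$ \cite{AGN,BCD} and an ellipsoid if $\alpha=\frac1{n+2}$ \cite{And96}.

This paper concerns the remaining, sub-affine-critical, powers $0<\alpha<\frac1{n+2}$ in dimensions $n\ge2$. For curves, Andrews \cite{And02} proved that the isoperimetric ratio generically blows up in this range. One therefore expects singularities of Type II, meaning that the second fundamental form $A$ satisfies
\[
\sup_{t<T}\ (T-t)^{\frac1{1+n\alpha}}\max_{M_t}|A|=\infty .
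\]
The natural models for such singularities are translators, that is, graphs of convex solutions to
\begin{equation}\label{eq-translator}
\det D^2u=(1+|Du|^2)^{\frac{n+2}2-\frac1{2\alpha}} .
\end{equation}
The rotationally symmetric translator is called the bowl.

With this motivation, B.~Choi, K.~Choi and S.~Kim \cite{CCK1} constructed families of translating surfaces in $\R^3$, and they proved in \cite{CCK2} that there are no others. There is one family for each closed shrinker of the flow of curves by the power $\frac\alpha{1-\alpha}$ of curvature, and the high level curves of its members approach that shrinker after rescaling. By \cite{And03}, these shrinkers are the circle and one $k$-fold symmetric curve $\Gamma_k$ for each integer $3\le k<\alpha^{-1/2}$, up to rotation. B.~Choi \cite{Choi} extended the construction to all dimensions.

These works provide the candidates for singularity models, but they do not decide whether a closed solution ever produces one of the new translators. For the mean curvature flow of closed embedded mean convex surfaces in $\R^3$, the only translator which appears is the rotationally symmetric one \cite{BC}. We show that the $\alpha$-GCF behaves differently: every family in \cite{CCK1} contains a singularity model.

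Write points of $\R^{n+1}$ as $(x,z)\in\R^n\times\R$, and let a closed subgroup $G\subset O(n)$ act irreducibly on the variable $x$.

\begin{definition}[Needle]\label{def-needle}
For a $G$-invariant solution $M_t$, let $L(t)$ be its extent in the $z$-direction, $\rho(t)=\max_{M_t}|x|$, and $R=L/\rho$. The solution is a \emph{needle} if $R(0)\ge R_*$, where $R_*=R_*(n,\alpha)$ is fixed in Lemma \ref{lem-basic}. The two points of $M_t$ on the $z$-axis are its \emph{tips}, and its intersections with the hyperplanes $z=\mathrm{const}$ are its \emph{slices}.

A \emph{rescaled tip} is obtained from $M_t$ by moving a tip to the origin, reflecting in $z$ if it is the upper tip, and dilating so that $K=1$ at the origin. The singularity is \emph{modeled on} $\Sigma$ if both rescaled tips converge locally smoothly to $\Sigma$ as $t\to T$. The \emph{slices converge to} $\Gamma$ if, whenever $t_i\to T$, slices of $M_{t_i}$ with $\operatorname{diam}\cdot\max_{M_{t_i}}|A|\to\infty$ converge to $\Gamma$ after dilation.
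\end{definition}

Let $D_k\subset O(2)$ be generated by the reflections in the lines at angles $0$ and $\pi/k$. A $D_k$-invariant surface is \emph{monotone} if the support function of each slice is nonincreasing on $[0,\pi/k]$.

\begin{theorem}[Symmetry breaking]\label{thm-surfaces}
Let $n=2$, $0<\alpha<\frac14$ and $k\ge3$. Every $D_k$-invariant needle develops a Type II singularity.
\begin{enumerate}[(a)]
\item Let $\alpha<k^{-2}$. There is a unique $D_k$-invariant translator $\Sigma_k$ with tip at the origin whose blow-down is the homogeneous solution with level curves homothetic to $\Gamma_k$. If $M_0$ is monotone and is not a surface of revolution, then the slices converge to $\Gamma_k$ and the singularity is modeled on $\Sigma_k$.
\item If $\alpha\ge k^{-2}$, the slices converge to the circle and the singularity is modeled on the bowl.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
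\centering\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $k=3$ & $k=4$ & $k=5$ & $k=6$\\ \hline\hline
$\frac19\le\alpha<\frac14$ & bowl & bowl & bowl & bowl\\ \hline
$\frac1{16}\le\alpha<\frac19$ & $\Sigma_3$ & bowl & bowl & bowl\\ \hline
$\frac1{25}\le\alpha<\frac1{16}$ & $\Sigma_3$ & $\Sigma_4$ & bowl & bowl\\ \hline
$\frac1{36}\le\alpha<\frac1{25}$ & $\Sigma_3$ & $\Sigma_4$ & $\Sigma_5$ & bowl\\ \hline
\end{tabular}
\vspace{.3cm}
\caption{singularity models of monotone non-rotational needles}
\end{table}

In higher dimensions the shrinkers are not classified, and we replace monotonicity by the stability condition of Definition \ref{def-stable}. Theorem \ref{thm-main} gives the precise form of the next result.

\begin{theorem}[Realization]\label{thm-realization}
Let $n\ge2$ and $0<\alpha<\frac1{n+2}$. For every $G$-stable closed shrinker $\Gamma\subset\R^n$ of the $\frac{\alpha}{1-\alpha}$-GCF, there is a closed convex $\alpha$-GCF in $\R^{n+1}$ whose singularity is of Type II and is modeled on a translator with level sets asymptotic to $\Gamma$. In particular, singularity models without rotational symmetry occur for all $n\ge2$ and all $\alpha<\frac1{2n+5}$.
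\end{theorem}

\begin{remark}[Stability and scope]
\begin{enumerate}[(a)]
\item A needle of revolution is modeled on the bowl by Theorem \ref{thm-needle}. In $\R^3$, adding a small positive multiple of $\operatorname{Re}(\xi_1+i\xi_2)^k$ to its initial support function on $\Sp^2$ makes it monotone and non-rotational. So for $\alpha<\frac19$, arbitrarily small smooth perturbations turn the bowl into any one of the $\Sigma_k$.
\item Each $\Sigma_k$ is the singularity model for a nonempty open set of $D_k$-invariant initial surfaces. See Lemma \ref{lem-shrinkers} and Theorem \ref{thm-main}.
\item We realize one member of each family in \cite{CCK1}. We do not decide whether the other members occur, and we do not treat initial data without symmetry.
\end{enumerate}
\end{remark}

The proofs involve two scales. The bulk of a needle has width $\rho$, while its tips are visible only at the scale $\rho R^{1-p}$ for some $p>2$, and $R\to\infty$. In Section \ref{sec-needle} we obtain smooth estimates at all intermediate scales. We use the entropy of Andrews \cite{And97} and his way of deriving lower speed bounds from the Harnack inequality \cite{And00}. That the entropy blows up on eccentric bodies, and that shrinkers satisfy an isotropy identity, is also central in \cite{AR}.

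The shape of the slices must then be carried in two directions. Section \ref{sec-tip} carries it from the bulk to the tips at a fixed time. Stability is used here to exclude the slowly growing Jacobi fields which parametrize the families of \cite{CCK1,Choi}. Section \ref{sec-construction} carries it forward in time. There the logarithmic rate at which the slices shrink serves as a Lyapunov function for the linearized flow, and it makes the tips negligible. Finitely many neutral modes are removed by a fixed point argument, as is usual in constructions of singularities; see for instance \cite{AV}. Theorem \ref{thm-surfaces} is not perturbative. It rests on a barrier, given in Section \ref{sec-surfaces}, which prevents the slices from becoming round when $\alpha k^2<1$.

\section{Preliminaries and main result}\label{sec-prelim}

We write $a\approx b$ if $C^{-1}b\le a\le Cb$. Positive constants $c$ and $C$ depend on $n$ and $\alpha$, and from Section \ref{sec-tip} on also on $G$ and $\Gamma$. Set
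\[
s=\tfrac1\alpha-n-2>0,\qquad p=2+\tfrac sn,\qquad\text{so that}\quad np=\tfrac1\alpha+n-2 .
\]
By irreducibility, the only $G$-invariant ellipsoids in $\R^n$ are centered balls. John's theorem therefore gives the following fact:
\begin{equation}\label{eq-john}
\text{a $G$-invariant convex body in $\R^n$ which contains $x$ contains $B_{|x|/n}$.}
\end{equation}

\subsection{Change of coordinates}
For a $1$-homogeneous function $H$ on a Euclidean space, put $\cD H(\xi)=|\xi|^{-2}\det(D^2H|_{\xi^\perp})$. On a hyperplane at distance one from the origin, this is the Hessian determinant of the restriction of $H$. It satisfies $\cD(H\circ J)=(\det J)^2(\cD H)\circ J$ for invertible linear maps $J$.

Let $H(\xi,t)$, with $\xi=(y,\zeta)\in\R^n\times\R$, be the support function of $M_t$. The $\alpha$-GCF is the case $\eps=1$ of
\begin{equation}\label{eq-H}
(-H_t)^{1/\alpha}\,\cD H=F_\eps:=(|y|^2+\eps^2\zeta^2)^{s/2}.
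\end{equation}
The solution \emph{normalized at} $t_0$ is
\[
\tilde H(y,\zeta,t)=H\big(y/\rho,\ \zeta/L,\ t_0+\rho^{1+(n-2)\alpha}L^{2\alpha}t\big),
\]
with $\rho$ and $L$ evaluated at $t_0$. It solves \eqref{eq-H} with $\eps=1/R(t_0)$. By \eqref{eq-john}, at $t=0$ it describes a body of diameter at most $C$ which contains a ball of radius $c$ centered on the axis. Near the lower or upper tip we use $v(y,t)=\tilde H(y,\mp1,t)$, which solves
\begin{equation}\label{eq-v}
(-v_t)^{1/\alpha}\det D^2v=(|y|^2+\eps^2)^{s/2}.
\end{equation}
Similarly, \eqref{eq-translator} is equivalent to the following equation for the Legendre transform $V=u^*$:
\begin{equation}\label{eq-V}
\det D^2V=(1+|y|^2)^{s/2}.
\end{equation}

As in \cite{CCK1,Choi}, let $S(z,\theta,t)$, $\theta\in\Sp^{n-1}$, be the support function of the slice at height $z$, and let $\fr[S]=\nabla^2S+S\,\mathrm{Id}$. The normal speed is $-S_t(1+S_z^2)^{-1/2}$, and $K=-S_{zz}(1+S_z^2)^{-\frac{n+2}2}/\det\fr[S]$. Hence
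\begin{equation}\label{eq-S}
(-S_t)^{1/\alpha}\det\fr[S]=-S_{zz}\,(1+S_z^2)^{s/2}.
\end{equation}

\subsection{Shrinkers and stability}
A \emph{shrinker} is a smooth closed convex hypersurface $\Gamma\subset\R^n$ whose support function $h>0$ satisfies $\det\fr[h]=h^{1-1/\alpha}$. It shrinks homothetically under the $\frac\alpha{1-\alpha}$-GCF. Define
\[
\cN(\psi)=\log\big((he^\psi)^{\frac1\alpha-1}\det\fr[he^\psi]\big),\qquad
\cA\psi=\operatorname{tr}\big(\fr[h]^{-1}\fr[h\psi]\big)-(n-1)\psi .
\]
Then $\cN(0)=0$, $\cN(\psi+a)=\cN(\psi)+npa$ for constants $a$, and the linearization of $\cN$ at $0$ is $\cA+np$. The operator $\cA$ is elliptic, self-adjoint and nonpositive on $L^2(\nu)$, where $d\nu=h^{2-1/\alpha}d\theta$, and its kernel consists of the constants. We write $\|\cdot\|$ for the norm of $L^2(\nu)$.

\begin{definition}[Stability]\label{def-stable}
Let $\Gamma$ be $G$-invariant, and let $X\subset L^2(\nu)$ consist of the $G$-invariant functions of mean zero. We call $\Gamma$ \emph{$G$-stable} if $\cA+np\le0$ on $X$. It is \emph{strictly} $G$-stable if, in addition, the kernel $X_0$ of $\cA+np$ in $X$ is trivial.
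\end{definition}

\begin{lemma}[Stable shrinkers]\label{lem-shrinkers}
\begin{enumerate}[(a)]
\item If there is a nonzero $G$-invariant spherical harmonic of degree $j\ge1$ with $j(j+n-2)<np$, then there is a $G$-stable shrinker which is not a sphere.
\item If $n=2$ and $\alpha<k^{-2}$, then $\Gamma_k$, placed so that $h$ is maximal at $\theta=0$, is strictly $D_k$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Existence is due to Andrews \cite{And00}. To obtain stability we use the variational construction, for which see also \cite{DWZ}. By \eqref{eq-john}, the scale invariant functional $\operatorname{Vol}^{(1/\alpha-2)/n}\int h^{2-1/\alpha}d\theta$ has a maximizer among $G$-invariant convex bodies, and $h>0$. By Aleksandrov's variation lemma, its surface area measure is $h^{1-1/\alpha}d\theta$ after scaling. It is then smooth by \cite{Caf1,Caf2}. For $\psi\in X$, the second variation along $h(1+t\psi)$ is a positive multiple of $\int\psi(\cA+np)\psi\,d\nu$, so the maximizer is $G$-stable. For the sphere $\cA$ is the Laplacian, and the hypothesis says that the sphere is not $G$-stable.

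(b) By Choi--Sun \cite{CS}, the operator $\cA+np$ on $L^2(\nu)$ has exactly $2k-1$ positive eigenvalues, and its kernel is spanned by $h_\theta/h$. An eigenfunction in $X$ has at least $2k$ zeros, so by Sturm's theorem it is not among the first $2k-1$. It is even, so it is not in the kernel.
\end{proof}

Extend $h$ to be $1$-homogeneous on $\R^n$. We have $D^2\Phi(h)=\Phi''Dh\otimes Dh+\Phi'D^2h$ and $D^2h\,y=0$. Thus, for every smooth positive support function $h$,
\begin{equation}\label{eq-det}
\det D^2\Phi(h)=\Phi''(\Phi'/h)^{n-1}\cdot h^{n+1}\cD h\qquad\text{on }\R^n\setminus\{0\}.
\end{equation}
For a shrinker, $h^{n+1}\cD h=(|y|/h)^s$. So a multiple $v_\Gamma$ of $h^p$ solves $\det D^2v_\Gamma=|y|^s$, and $v_\Gamma\in C^2(\R^n)$ because $p>2$. Its Legendre transform $u_\Gamma$ is the homogeneous blow-down of \cite{CCK1,Choi}, whose level sets are homothetic to $\Gamma$.

\subsection{Main result}
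The first statement describes all needles.

\begin{theorem}[Type II collapse]\label{thm-needle}
Every needle satisfies $R(t)\ge cR(0)\big(\frac T{T-t}\big)^c$. For $t\ge T/2$, at either tip,
\[
K^{1/n}\approx\max_{M_t}|A|\approx R^{p-1}/\rho\ \ge\ cR^{p-1}(T-t)^{-\frac1{1+n\alpha}}.
\]
For every sequence $t_i\to T$, a subsequence of the rescaled tips converges locally smoothly to a $G$-invariant entire translator.
\end{theorem}

\begin{theorem}[Realization]\label{thm-main}
Let $\Gamma$ be a $G$-stable shrinker.
\begin{enumerate}[(i)]
\item Equation \eqref{eq-V} has exactly one $G$-invariant entire convex solution with $V(0)=0$ and $V=v_\Gamma+O(|y|^\beta)$ at infinity for some $\beta<p$. Let $\Sigma_\Gamma$ be the graph of $V^*$.
\item There is a needle whose slices converge to $\Gamma$ and whose singularity is modeled on $\Sigma_\Gamma$.
\item If $\Gamma$ is strictly $G$-stable, then (ii) holds for a nonempty set of initial data which is open, in the Hausdorff distance, among $G$-invariant initial data.
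\end{enumerate}
\end{theorem}

These two theorems imply Theorem \ref{thm-realization}. For its last assertion, let $G$ be the symmetry group of a regular simplex in $\R^n$. It has an invariant harmonic of degree $3$, and $3(n+1)<np$ is equivalent to $\alpha<\frac1{2n+5}$. So Lemma \ref{lem-shrinkers}(a) applies.

\section{Estimates on needles}\label{sec-needle}

We also use the time variable $\tau=\log\frac T{T-t}$.

\begin{lemma}[Speed and aspect ratio]\label{lem-basic}
If $R_*$ is large and the origin is the extinction point, then every needle satisfies
\begin{enumerate}[(a)]
\item $T-t\approx\rho^{1+(n-2)\alpha}L^{2\alpha}$ and $H\approx\rho|y|+L|\zeta|$ for all $t$;
\item $(T-t)(-H_t)\approx H$ for $t\ge T/8$;
\item $ce^{c(\tau_2-\tau_1)}\le R(\tau_2)/R(\tau_1)\le Ce^{C(\tau_2-\tau_1)}$ for $0\le\tau_1\le\tau_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1.} For now, take as origin any point on the axis inside $M_t$, and let
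\[
\mathcal E=\operatorname{Vol}^{\frac{1/\alpha-1}{n+1}}\int_{\Sp^n}H^{1-1/\alpha}d\xi .
\]
Let $\pi$ and $\bar\pi$ be the probability measures on $\Sp^n$ proportional to $H^{1-1/\alpha}d\xi$ and $HK^{-1}d\xi$. With $\phi=K^\alpha/H$, we have $d\bar\pi/d\pi=(\phi/\phi_0)^{-1/\alpha}$ for a constant $\phi_0$ in the range of $\phi$. Differentiating gives
\begin{equation}\label{eq-entropy}
\frac d{dt}\log\mathcal E=\Big(\frac1\alpha-1\Big)\int(\phi-\phi_0)\Big(1-\frac{d\bar\pi}{d\pi}\Big)d\pi\ge0 .
\end{equation}
If $R\ge1$, then $\int_{\Sp^n}(|y|+R|\zeta|)^{1-1/\alpha}\approx R^{-1}$. Hence $\mathcal E\ge cR^{s/(n+1)}$ for every choice of origin, and $\mathcal E\le CR^{s/(n+1)}$ if $H\approx\rho|y|+L|\zeta|$. Such an origin exists at any given time $t_2$. Thus $R(t_2)\ge cR(t_1)$ for $t_1\le t_2$, as long as $R\ge1$. For large $R_*$, continuity shows that this holds for all times.

{\bf Step 2.} Normalize at any time. Since $F_\eps\le|\xi|^s$, comparison with a shrinking ball shows that $\tilde H$ exists for a time at least $c$. We claim that
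\begin{equation}\label{eq-displacement}
\delta:=\tilde H(\xi_0,0)-\tilde H(\xi_0,t)\ge ct^{\frac1{2\alpha}}\qquad\text{for }|\xi_0|=1 .
\end{equation}
Let $B$ be the ball of radius $\delta$ about $\xi_0$ in $\xi_0+\xi_0^\perp$. As $|D\tilde H|\le C$, we have $\int_0^t(-\tilde H_t)\,dt\le C\delta$ on $B$, and $\int_B\cD\tilde H\le C$ at each time. Since $\xi_0^\perp$ contains a horizontal direction, $\int_BF_\eps\ge c\delta^{n+s}$. We average $\cD\tilde H=F_\eps(-\tilde H_t)^{-1/\alpha}$ in time and apply Jensen's inequality. This gives $C\ge c\delta^{n+s}(t/\delta)^{1/\alpha}=c\delta^{-2}t^{1/\alpha}$, which is \eqref{eq-displacement}.

By \eqref{eq-displacement}, the lifetime of $\tilde H$ is at most $C$, and its extinction point has distance at least $c$ from the hypersurface at time $0$. This proves (a).

The Harnack inequality \cite{Chow91,And94} says that $t^{\frac{n\alpha}{1+n\alpha}}(-H_t)(\xi,t)$ is nondecreasing in $t$. Integrating over $[t,T]$ gives the upper bound in (b). Integrating over $[t-\frac{T-t}{16},t]$ and using \eqref{eq-displacement} gives the lower bound.

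{\bf Step 3.} The upper bound in (c) follows from (a), since $\rho$ and $L$ decrease. For the lower bound consider $\chi=\zeta H_\zeta/H$, which is bounded by (a). The divergence theorem in the body gives $\int\chi\,d\bar\pi=\frac1{n+1}$. The vector field $\zeta H^{1-1/\alpha}|\xi|^s\mathbf e_{n+1}$ is homogeneous of degree $-n$, so its divergence has integral zero over $\Sp^n$. This gives
\[
\int\chi\,d\pi=\frac{1+s\int\zeta^2d\pi}{n+1+s}\le\frac{1+CR^{-2}}{n+1+s}.
\]
For large $R_*$ it follows that $\int|1-d\bar\pi/d\pi|\,d\pi\ge c$. By (b) and \eqref{eq-entropy}, $\frac d{d\tau}\log\mathcal E\ge c$ for $t\ge T/8$. Since $\mathcal E\approx R^{s/(n+1)}$, this proves (c).
\end{proof}

From now on the origin is the extinction point. For a normalized solution, with $\eps=1/R$ and $v$ as in \eqref{eq-v}, let
\[
v_\lambda(y,t)=\lambda^{-p}\big(v(\lambda y,\lambda^pt)-v(0,0)\big).
\]
This function solves \eqref{eq-v} with $\eps/\lambda$ in place of $\eps$.

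\begin{lemma}[Estimates at all scales]\label{lem-smooth}
Normalize at a time $\tau\ge\frac15$, and let $\Lambda>1$. The following hold at $t=0$, with constants depending on $\Lambda$.
\begin{enumerate}[(a)]
\item $v(y)-v(0)\approx|y|^2(|y|+\eps)^{p-2}$ for $|y|\le\Lambda$.
\item For $\eps\le\lambda\le1$ and $\Lambda^{-1}\le|y|\le\Lambda$, we have $D^2v_\lambda\ge c$, and each space-time derivative of $v_\lambda$ is bounded. If $\lambda=\eps$, this holds for all $|y|\le\Lambda$.
\item The corresponding bounds hold for $\tilde H$ on $\Sp^n\cap\{|y|\ge\Lambda^{-1}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, $v$ is minimal at $0$. Let $m(r)=\max_{\p B_r}v-v(0)$. By \eqref{eq-john}, $v-v(0)\ge m(r)$ on $\p B_{nr}$. Hence
\[
B_{m(r)/(nr)}\subset Dv(B_{nr}),\qquad Dv(B_{r/2})\subset B_{2m(r)/r}.
\]
Lemma \ref{lem-basic}(b) gives $\det D^2v\approx(|y|+\eps)^s$ on bounded sets. Comparing volumes yields $m(r)\approx r^2(r+\eps)^{s/n}$, and (a) follows. Parts (b) and (c) are proved in Appendix \ref{sec-appendix}.
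\end{proof}

We translate this into estimates for slices. Let $d$ be the vertical distance from a slice to the nearer tip, and put
\[
\lambda=\lambda(z,t)=(d/L)^{1/p}.
\]
For small $|y|$, the point with normalized normal $(y,\mp1)$ has $d/L=y\cdot Dv-v+v(0)$ and $|S_z|=\eps/|y|$. By (a) and convexity, $d/L\approx|y|^2(|y|+\eps)^{p-2}$.

Near a slice with $\lambda\ge\eps$, we measure $S$, $z$ and $t$ in the \emph{natural units} $\rho\lambda^{p-1}$, $d$ and $(T-t)\lambda^p$. By Lemma \ref{lem-smooth}, in these units $S$, $-S_t$, $-S_{zz}$ and the eigenvalues of $\fr[S]$ are comparable to $1$, and each derivative of $S$ is bounded. In the original units,
\begin{equation}\label{eq-slope}
S_z^2+S|S_{zz}|\le C(\lambda R)^{-2}\ \text{ if }\lambda\ge\eps,\qquad
|S_z|\ge c\min\{1,(\lambda R)^{-1}\}\ \text{ if }\lambda\le c .
\end{equation}

\begin{lemma}[Speed near a tip]\label{lem-speed}
There is $\gamma_0>0$ such that, for the solution normalized at any $\tau\ge\frac14$, the speed $\sigma=-v_t$ satisfies $\operatorname{osc}_{B_\lambda}\sigma(\cdot,0)\le C\lambda^{\gamma_0}$ for $\eps\le\lambda\le1$.
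\end{lemma}

\begin{proof}
We work with $v_\lambda$, whose speed we also call $\sigma$. Let $\cL=v_\lambda^{ij}\p_{ij}-(\alpha\sigma)^{-1}\p_t$. Differentiating \eqref{eq-v} gives $\cL\sigma=0$ and $\cL(y\cdot Dv_\lambda)\ge2n$.

Let $N$ be large and $\eps\le\lambda\le c(N)$. On $Q=B_3\times[-3N,0]$ we have $\sigma\approx1$ and $0\le y\cdot Dv_\lambda\le C'$, with constants independent of $N$. So for small $c'$, the function
\[
\beta=y\cdot Dv_\lambda+c'(t+N)-C'
\]
is a subsolution. It satisfies $\beta\le0$ at $t=-N$ and $\beta\le c'N$ in $Q$. We fix $N$ so that $\beta\ge1$ for $t\ge-1$.

One of $\sigma-\inf_Q\sigma$ and $\sup_Q\sigma-\sigma$, call it $\phi$, is at least $\frac12\operatorname{osc}_Q\sigma$ at $(\mathbf e_1,-2N)$. By Lemma \ref{lem-smooth}, $\cL$ is uniformly parabolic on the connected annulus $B_3\setminus B_{1/2}$. The Krylov--Safonov Harnack inequality gives $\phi\ge c\operatorname{osc}_Q\sigma$ on $\p B_1\times[-N,0]$. Comparison with a multiple of $\beta$ gives the same bound, with a smaller $c$, on $B_1\times[-1,0]$. Thus the oscillation of $\sigma$ there is at most $(1-c)\operatorname{osc}_Q\sigma$, and we iterate.
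\end{proof}

Define $V_\lambda=\sigma(0,0)^{\frac1{n\alpha}}v_\lambda(\cdot,0)$. By Lemma \ref{lem-speed}, on each bounded set and for $\lambda\ge\eps$,
\begin{equation}\label{eq-Vlambda}
\det D^2V_\lambda=\big(1+O(\lambda^{\gamma_0})\big)\big(|y|^2+(\lambda R)^{-2}\big)^{s/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-needle}]
The bound on $R$ is Lemma \ref{lem-basic}(c). For $\lambda=\eps$, the horizontal and vertical units both equal $\ell=\rho R^{1-p}$. So Lemma \ref{lem-smooth} shows that the principal curvatures are comparable to $1/\ell$ where $\lambda\le\eps$. Where $\lambda\ge\eps$, the vertical unit is the larger one, and the same lemma gives $|A|\le C/(\rho\lambda^{p-1})\le C/\ell$. Also $T-t\ge c\rho^{1+n\alpha}$ by Lemma \ref{lem-basic}(a).

Since $\det D^2V_\eps(0)=1$, the rescaled tip is given by the graph of $V_\eps^*$. By Lemma \ref{lem-smooth} and \eqref{eq-Vlambda}, the functions $V_\eps$ subconverge smoothly to an entire solution of \eqref{eq-V} with superlinear growth. Its Legendre transform is an entire translator.
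\end{proof}

\section{Asymptotics near the tips}\label{sec-tip}

In this section and the next, $\Gamma$ is a $G$-stable shrinker. Let $\psi_j$ be an orthonormal basis of $X$ with $\cA\psi_j=-\mu_j\psi_j$, so that $\mu_j\ge np$. We extend $\psi_j$ to be $0$-homogeneous.

\begin{lemma}[Jacobi fields]\label{lem-jacobi}
Let $\varphi$ be a $G$-invariant solution of $v_\Gamma^{ij}\varphi_{ij}=0$ on $\{0<h<r\}$, where $r\le\infty$, and suppose that $\varphi$ is bounded near $0$. Then
\[
\varphi=a_0+\sum_j a_jh^{\beta_j}\psi_j
\]
with $\beta_j\ge p$, and $\beta_j>p$ if $\Gamma$ is strictly $G$-stable. In particular, a $G$-invariant solution with $|\varphi|\le1$ on $B_1\setminus\{0\}$ satisfies $|\varphi-a_0|\le C_*|y|^p$.
\end{lemma}

\begin{proof}
The differentials of $h$ and $\psi_j$ are orthogonal with respect to $(D^2v_\Gamma)^{-1}$. The formula for $D^2\Phi(h)$ then shows that $h^\beta\psi_j$ is a solution exactly when
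\[
\tfrac{\beta(\beta-1)}{p-1}+(n-1)\beta=\mu_j .
\]
The left side equals $np$ at $\beta=p$. So one root is negative and the other is at least $p$, with equality only if $\mu_j=np$. For the constant eigenfunction, the roots are $0$ and $1-(n-1)(p-1)<0$. We expand $\varphi$ on the level sets of $h$ and discard the unbounded terms. The last assertion holds in $L^2(\nu)$ on each level set, and hence pointwise by interior estimates.
\end{proof}

\begin{lemma}[Uniqueness]\label{lem-unique}
Let $0<\beta<p$, or let $\beta=p$ if $\Gamma$ is strictly $G$-stable. Then \eqref{eq-V} has at most one $G$-invariant entire convex solution with $V(0)=0$ and $V=v_\Gamma+o(|y|^\beta)$.
\end{lemma}

\begin{proof}
By the interior estimates of \cite{Caf1,Caf2}, such a solution is smooth, and $r^{-p}V(ry)\to v_\Gamma$ smoothly away from $0$. Suppose that the difference $\varphi$ of two solutions is not zero. It satisfies the maximum principle and $\varphi(0)=0$, so it vanishes somewhere on every sphere $\p B_r$.

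Let $m(r)=\max_{\bar B_r}|\varphi|$. Since $r^{-\beta}m(r)\to0$, there are $r_i\to\infty$ with $m(r)\le(r/r_i)^\beta m(r_i)$ for $r\ge r_i$. The functions $\varphi(r_iy)/m(r_i)$ subconverge on $\R^n\setminus\{0\}$ to a $G$-invariant Jacobi field bounded by $\max\{1,|y|^\beta\}$. By Lemma \ref{lem-jacobi} it is constant. But its absolute value takes both values $0$ and $1$ on $\p B_1$.
\end{proof}

For a needle, we decompose
\begin{equation}\label{eq-psi}
w:=\log(S/h)=\bar w(z,t)+\psi(z,\theta,t),\qquad\psi(z,\cdot,t)\in X,
\end{equation}
and let $e=\|\psi\|$. By \eqref{eq-john}, $|\psi|\le C$. Fix a time $\tau\ge\frac14$ and one of the tips. On the corresponding half of the needle we regard $e$ as a function of $\lambda$, and we set $E(\lambda)=\sup_{B_1}|V_\lambda-v_\Gamma|$.

\begin{proposition}[From the bulk to the tip]\label{prop-neck}
There are $\gamma>0$ and $C_1>1$ such that the following hold with $\omega(\lambda)=\lambda^\gamma+(\lambda R)^{-\gamma}$.
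\begin{enumerate}[(a)]
\item If $\eps\le\lambda\le C_1^{-1}$, then $e(\lambda)\le CE(C_1\lambda)$ and $E(\lambda/C_1)\le C\big(e(\lambda)^{1/2}+\omega(\lambda)\big)$.
\item If $0<\kappa<\gamma/2$, $\lambda_1\le C_1^{-1}$ and $\eps\le\lambda\le C_1^{-2}\lambda_1$, then
\[
E(\lambda)+e(\lambda)\le C_\kappa(\lambda_1/\lambda)^\kappa\big(e(\lambda_1)^{1/2}+\lambda_1^\gamma\big)+C_\kappa(\lambda R)^{-\gamma}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq-Vlambda}, for small $\gamma$ we have $\det D^2V_\lambda=|y|^s+O(\omega^n)$ on bounded sets. Recall that $\det(P+2\varrho I)\ge\det P+(2\varrho)^n$ for $P\ge0$. So on any fixed ball, for $\varrho=C\omega$,
\begin{equation}\label{eq-nomax}
V_\lambda+\varrho|y|^2-v_\Gamma\quad\text{and}\quad v_\Gamma+\varrho|y|^2-V_\lambda\quad\text{have no local maximum.}
\end{equation}

(a) Let $U=V_\lambda^*$. Up to scaling, the slice bounds $\mathcal K=\{U\le l\}$ for some $l\approx1$, and $B_c\subset\mathcal K\subset B_C$. Choose $C_1$ so large that $DU(\mathcal K)$ and $Du_\Gamma(\mathcal K)$ lie between $B_{1/C_1}$ and $B_{C_1}$. Then $|U-u_\Gamma|\le CE(C_1\lambda)$ on $\mathcal K$. This gives the first inequality, since $u_\Gamma$ is homogeneous with level sets homothetic to $\Gamma$.

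Conversely, $|\psi|\le Ce^{1/2}$ by interpolation. So $U-u_\Gamma$ oscillates by at most $Ce^{1/2}$ on $\p\mathcal K$. Taking Legendre transforms in \eqref{eq-nomax}, we see that $(V_\lambda+\varrho|y|^2)^*-u_\Gamma$ and $(v_\Gamma+\varrho|y|^2)^*-U$ have no local minimum inside $\mathcal K$. These functions differ from $\pm(U-u_\Gamma)$ by $O(\varrho)$. As $U(0)=u_\Gamma(0)=0$, we get $|U-u_\Gamma|\le C(e^{1/2}+\omega)$ on $\mathcal K$. Transforming back gives the second inequality.

(b) We claim that for each $\vartheta\in(0,\frac12)$ there are $\delta_\vartheta,C_\vartheta>0$ such that, for $\eps\le\lambda\le1$,
\begin{equation}\label{eq-iteration}
E(\lambda)\le\delta_\vartheta\quad\text{implies}\quad E(\vartheta\lambda)\le2C_*E(\lambda)+C_\vartheta\omega(\lambda).
\end{equation}
Since $E(\vartheta\lambda)\le\vartheta^{-p}E(\lambda)$, a failure of this claim yields a sequence with $E(\lambda)\to0$, $\omega(\lambda)/E(\lambda)\to0$ and $E(\vartheta\lambda)>2C_*E(\lambda)$. By Lemma \ref{lem-smooth}, $V_\lambda\to v_\Gamma$ smoothly on $B_1\setminus\{0\}$. Thus $\varphi_i=(V_\lambda-v_\Gamma)/E(\lambda)$ subconverges locally uniformly there to a $G$-invariant Jacobi field $\varphi$, and $|\varphi-a_0|\le C_*|y|^p$ by Lemma \ref{lem-jacobi}. By \eqref{eq-nomax} on small balls, the convergence is uniform near $0$ as well. Since $\varphi_i(0)=0$, we have $a_0=0$. Hence $\limsup E(\vartheta\lambda)/E(\lambda)\le C_*$, a contradiction.

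Choose $\vartheta$ with $2C_*\le\vartheta^{-\kappa}$, and iterate \eqref{eq-iteration} from $\lambda_1/C_1$. Part (a) and summation of geometric series give the asserted bound for $E$, as long as this bound is at most $\delta_\vartheta$. The bound increases as $\lambda$ decreases. Once it exceeds $\delta_\vartheta$, it holds with a larger $C_\kappa$ because $E\le C$. The bound for $e$ then follows from (a).
\end{proof}

\section{Construction of solutions}\label{sec-construction}

Let $b(\tau)$ be the $X_0$-component of $\psi$ on the slice $z=0$, on which $\lambda\approx1$. Define
\[
\delta(\tau)=\sup_z\lambda^p\|\psi\|,\qquad W(\tau)=\sup_z\lambda^p\|\psi-b(\tau)\| .
\]
Then $\delta\le W+\|b\|$. The next proposition says that, as long as $\delta$ is small, $W$ is much smaller and $b$ is almost constant.

\begin{proposition}[Improvement]\label{prop-improve}
For every sufficiently small $\eta>0$ there are $\eta'\in(0,\eta)$ and $C_\eta$ such that the following holds if $R(0)$ is large, depending on $\eta$. Suppose that $\delta\le2R^{-\eta}$ on $[\frac14,\tau_1]$, where $\tau_1\ge1$, and that $W(1)\le R(0)^{-2\eta}$. Then
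\begin{equation}\label{eq-improve}
W(\tau)+\|b(\tau)-b(\tau')\|\le C_\eta R(\tau)^{-\eta-\eta'}
\end{equation}
for $\tau,\tau'\in[1,\tau_1]$ with $|\tau-\tau'|\le1$. Moreover, for $\tau\in[\frac14,\tau_1]$ and $\lambda\ge1/R$,
\begin{equation}\label{eq-small}
e\le C_\eta R^{-2\eta'}+C_\eta(\lambda R)^{-\gamma},
\end{equation}
and $E(\lambda)$ satisfies the same bound if also $\lambda\le R^{-\eta/(2p)}$.
\end{proposition}

\begin{proof}
{\bf Step 1.} If $\lambda\ge R^{-\eta/(2p)}$, then $e\le2R^{-\eta/2}$. For smaller $\lambda$ we apply Proposition \ref{prop-neck}(b) with $\lambda_1=C_1^2R^{-\eta/(2p)}$. Since $(\lambda_1/\lambda)^\kappa\le R^\kappa$, a small choice of $\kappa$ gives \eqref{eq-small} and the bound for $E$. We may assume that $\eta'\le\gamma/4$.

{\bf Step 2.} Fix an integer $j\in[1,\tau_1]$, and let
\[
\fe=R(j)^{-\eta-\eta'},\qquad\mathcal U=\big\{(z,\tau):\ \lambda\ge R^{-1/2},\ j\le\tau\le\min\{j+1,\tau_1\}\big\}.
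\]
Below, only the constants multiplying $\fe$ depend on $\eta$. In terms of \eqref{eq-psi}, equation \eqref{eq-S} reads
\begin{equation}\label{eq-w}
\tfrac1\alpha\log(-w_t)-\log(-w_{zz}-w_z^2)+\cN(w)=\tfrac s2\log(1+S_z^2).
\end{equation}
Define
\[
f=-(T-t)\bar w_t,\qquad Z=-\bar w_{zz}-\bar w_z^2,\qquad
\cQ=\p_\tau-\frac{\alpha f}Z\big(\p_{zz}+2\bar w_z\p_z\big).
\]
Then $f\approx\lambda^{-p}\ge1$, and $Z\approx d^{-2}$ by Jensen's inequality.

Around a point of $\mathcal U$, take a backward cylinder of size $c$ in natural units. On it, $e\le C_\eta\min\{R^{-2\eta'},R^{-\eta}f\}$. Each derivative of $\psi$ is bounded in natural units, so interpolation gives $|\psi|_{C^3}^2\le C\sup e^{3/2}$. This quantity is $O(\fe f)$, and it is also $o(1)$ as $R(0)\to\infty$. The right side of \eqref{eq-w} and its derivatives in natural units are $O(R^{-1})$.

Now expand \eqref{eq-w} around $\bar w$. The terms linear in $\psi$ have mean zero. Hence
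\begin{equation}\label{eq-Qpsi}
\cQ\psi=\alpha f(\cA+np)\psi+O(\fe f^2),
\end{equation}
and $\frac1\alpha\log(-\bar w_t)-\log Z+np\,\bar w=o(1)$ in $C^1$, in natural units. Differentiating the latter in $t$ gives
\begin{equation}\label{eq-Qf}
\cQ f=(\alpha np+o(1))f^2-f\ \ge\ f+c_0f^2-C_0 .
\end{equation}
On the lateral boundary of $\mathcal U$ we have $f\ge cR^{p/2}\ge c/\fe$. Thus a function bounded by $C$ is $O(\fe f)$ there.

{\bf Step 3.} We adapt the proof of Harris' ergodic theorem in \cite{HM}. For a small $\vartheta>0$ and a function $u$ on $\mathcal U$, put
\[
|u|_\tau=\sup_z\frac{|u(z,\tau)|}{1+\vartheta f},\qquad[u]_\tau=\inf_{a\in\R}|u-a|_\tau .
\]
Suppose that $|u|\le C$ and $|\cQ u|\le C\fe f^2$. We claim that
\begin{equation}\label{eq-harris}
|u|_\tau\le C|u|_j+C\fe,\qquad[u]_{j+1}\le(1-c)[u]_j+C\fe,
\end{equation}
where the second inequality assumes $j+1\le\tau_1$.

By \eqref{eq-Qf}, the function $\beta=1+\vartheta(e^{j-\tau}f+C_0(\tau-j))$ satisfies $\cQ\beta\ge c\vartheta f^2$. The maximum principle gives $|u|\le m\beta$ with $m=|u|_j+C_\vartheta\fe$. This is the first inequality.

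For the second, we first subtract a constant so that $|u|_j=[u]_j$. Choose an interval $I$ of heights which, at time $j+1$, contains the $cL$-neighborhood of $\{0\}\cup\{f\le16C_0\}$ and on which $\lambda\ge c$. On $I\times[j,j+1]$, the operator $\cQ$ is uniformly parabolic with bounded coefficients in the variables $(z/L(j),\tau)$, and $|u|\le(1+C\vartheta)m$. Replacing $u$ by $-u$ if necessary, we may assume that $u(0,j+\frac12)\le0$. The Harnack inequality for $(1+C\vartheta)m-u$ gives
\[
u\le(1-c)(1+C\vartheta)m+C\fe\le(1-3C_0\vartheta)m\qquad\text{on }\{f\le16C_0,\ \tau=j+1\},
\]
provided that $\vartheta$ is small and $C_\vartheta$ is large. At time $j+1$ we also have $|u|\le m(1+C_0\vartheta+\frac12\vartheta f)$ everywhere. Together these give
\[
|u+2C_0\vartheta m|\le m\big(1-C_0\vartheta+\tfrac34\vartheta f\big)\le(1-c)\,m\,(1+\vartheta f),
\]
and \eqref{eq-harris} follows.

{\bf Step 4.} Let $a_i(z,\tau)$ be the coordinates of the $X_0$-component of $\psi$, and let $a^\perp$ be the norm of the remaining component. By \eqref{eq-Qpsi}, the estimates \eqref{eq-harris} apply to each $a_i$, also after subtracting a bounded constant. By stability, $\cQ a^\perp+c_1fa^\perp\le C\fe f^2$ wherever $a^\perp>0$, for some $c_1>0$. If $\vartheta$ and $c_2$ are small, then \eqref{eq-Qf} gives
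\[
(\cQ+c_1f)\big(e^{-c_2(\tau-j)}(1+\vartheta f)\big)\ge c\vartheta f^2 .
\]
Hence $|a^\perp|_\tau\le e^{-c_2(\tau-j)}|a^\perp|_j+C\fe$.

The quantity $\tilde W(\tau)=|a^\perp|_\tau+\sum_i[a_i]_\tau$ satisfies $c\tilde W\le W\le C\tilde W+C/R$. We have shown that
\[
\tilde W(j+1)\le(1-c)\tilde W(j)+C\fe,\qquad W(\tau)+\|b(\tau)-b(j)\|\le CW(j)+C\fe
\]
for $j\le\tau\le\min\{j+1,\tau_1\}$, with $c$ independent of $\eta$. For small $\eta$, Lemma \ref{lem-basic}(c) gives $(R(j)/R(i))^{2\eta}\le C(1-c)^{-(j-i)/2}$ for $i\le j$. Iteration now proves \eqref{eq-improve}.
\end{proof}

To start the argument we need solutions whose slices are close to $\Gamma$ during one unit of time. We obtain them by replacing the round slices of a rotationally symmetric solution with copies of a fixed hypersurface. The inner barriers of \cite{CCK1} are built in the same way.

\begin{lemma}[Initial data]\label{lem-initial}
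Let $\eps>0$ and $b\in X_0$ be small, and put $h_b=he^b$. Suppose that $M_0$ is $G$-invariant and that
\begin{equation}\label{eq-initial}
\big|H(y,\eps\zeta,0)-(h_b(y)^2+\zeta^2)^{1/2}\big|<2\eps\qquad\text{on }\Sp^n .
\end{equation}
Then $R(0)\approx1/\eps$, and $\lambda^p\|\psi-b\|\le C(\|b\|^2+\eps^{c_3})$ for $\frac14\le\tau\le1$, where $c_3=c_3(n,\alpha)>0$.
\end{lemma}

\begin{proof}
In this proof we keep the origin used in \eqref{eq-initial}. The function $\hat H=H(y,\eps\zeta,\eps^{-2\alpha}t)$ solves \eqref{eq-H}. Let $\Phi(|y|,\zeta,t)$ be the solution of \eqref{eq-H} starting from the unit sphere. Both are linear images of needles, so Lemma \ref{lem-basic} applies, and their lifetimes are comparable to $1$.

The function $H^b=\Phi(h_b(y),\zeta,t)$ is the support function of a body whose slices have support functions proportional to $h_b$. By \eqref{eq-det}, away from the poles $y=0$,
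\[
(-H^b_t)^{1/\alpha}\cD H^b=e^{\cN(b)}\big(|y|^2+\eps^2\zeta^2|y|^2/h_b^2\big)^{s/2}.
\]
Here $\cN(b)=O(\|b\|^2)$, because $b\in X_0$.

Let $H_1,H_2$ be $\hat H,H^b$ in either order, with right sides $F_1,F_2$ and lifetimes $T_1,T_2$. On $\Sp^n$ we have $F_2\le(1+\beta)F_1+C\eps^{s'}$, where $\beta=C\|b\|^2$ and $s'=\min\{s,1\}$. Put $\varrho=\eps^{c_3}$ with $c_3(n+\frac1\alpha)<s'$, and define
\[
\underline H(\xi,t)=\kappa\big(H_1(\xi,\mu t)+\varrho(2-\mu t/T_1)|\xi|\big),\qquad\mu t<T_1 .
\]
Here $\kappa=1-C\varrho$ is chosen so that $\underline H<H_2$ at $t=0$, and $\mu$ is defined by $(\kappa\mu)^{1/\alpha}\kappa^n=1+\beta$.

Suppose that $\underline H$ touches $H_2$ for a first time. If the contact point is not a pole, then
\[
F_2\ge(-\underline H_t)^{1/\alpha}\cD\underline H\ge(1+\beta)F_1+c\varrho^{n+1/\alpha}
\]
there, which is false for small $\eps$. At a pole, contact forces $-\p_tH_2\ge c\varrho$. It also forces $D_y^2\hat H\ge c\varrho$ if $H_2=\hat H$, and $\p_1^2\Phi\ge c\varrho$ if $H_2=H^b$. Equation \eqref{eq-H} for $\hat H$ or $\Phi$ at the pole then gives $\eps^s\ge c\varrho^{n+1/\alpha}$, which is again false.

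So $\underline H<H_2$ in both orders. It follows that $|T_1-T_2|\le C(\beta+\varrho)$. By Lemma \ref{lem-basic}(b), the two bodies have Hausdorff distance at most $C(\beta+\varrho)$ for $\frac14\le\tau\le1$. They contain a common ball of radius $c$, and $|S_z|\le CS/d$ by concavity in $z$. Hence the logarithms of the support functions of their slices differ by at most $C(\beta+\varrho)\lambda^{-p}$ wherever this quantity is small. Elsewhere the assertion follows from $|\psi|\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $\eta<c_3/2$ and $\eta'$ as in Proposition \ref{prop-improve}. Constants may now depend on $\eta$. Let $\eps$ be small, and let $\mathcal B$ be the closed ball of radius $\eps^{\eta+\eta'/2}$ in $X_0$.

For $b_0\in\mathcal B$, mollify $(h_{b_0}^2+\zeta^2)^{1/2}$ over rotations with a conjugation invariant kernel, and add $\eps|\xi|$. This yields smooth $G$-invariant initial data with $K>0$ which satisfy \eqref{eq-initial} and depend continuously on $b_0$. The solution depends continuously on $b_0$ on compact time intervals. So do $T$ and the extinction point, by the comparison principle. Lemma \ref{lem-initial} gives
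\[
R^\eta\delta<1\ \text{ on }[\tfrac14,1],\qquad W(1)\le R(0)^{-2\eta},\qquad\|b(1)-b_0\|\le\eps^{\eta+\eta'}.
\]

Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\Psi(b_0)=b(1)+\sum_{j\ge1}\chi_j\big(b(j+1)-b(j)\big),\qquad\chi_j=\chi\Big(\max_{[1/4,\,j+1]}R^\eta\delta\Big).
\]
By \eqref{eq-improve}, the $j$-th term has norm at most $CR(j)^{-\eta-\eta'}$. By Lemma \ref{lem-basic}(c) the series converges uniformly. So $\Psi$ is continuous and $\|\Psi(b_0)-b_0\|\le C\eps^{\eta+\eta'}$. Brouwer's theorem, applied to $b_0\mapsto b_0-\Psi(b_0)$, provides $b_0\in\mathcal B$ with $\Psi(b_0)=0$.

For this $b_0$, suppose that $R^\eta\delta$ first reaches $1$ at a time $\tau_1\in[j,j+1)$. Then $\chi_i=1$ for $i<j$, so
\[
\|b(j)\|=\Big\|\sum_{i\ge j}\chi_i\big(b(i+1)-b(i)\big)\Big\|\le CR(j)^{-\eta-\eta'}.
\]
With \eqref{eq-improve} this gives $\delta(\tau_1)\le CR(\tau_1)^{-\eta-\eta'}$, a contradiction for small $\eps$.

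Hence \eqref{eq-small} holds for all $\tau\ge\frac14$. The diameter of a slice times $\max|A|$ is comparable to $(\lambda R)^{p-1}$ if $\lambda R\ge1$, and is bounded otherwise. So the slices converge to $\Gamma$. For fixed $r\ge1$ and large $\tau$, the bound for $E$ gives
\[
\sup_{B_r}|V_{1/R}-v_\Gamma|=r^pE(r/R)\le Cr^pR^{-2\eta'}+Cr^{p-\gamma}.
\]
Thus every subsequential limit in Theorem \ref{thm-needle} satisfies $V=v_\Gamma+O(|y|^{p-\gamma})$. Lemma \ref{lem-unique} now gives (i) and (ii). If $\Gamma$ is strictly $G$-stable, then $b\equiv0$, and the argument applies to all $G$-invariant initial data satisfying \eqref{eq-initial}. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{thm-surfaces}}\label{sec-surfaces}

Let $n=2$ and $G=D_k$, and regard $\theta$ as an angle. The singularity is of Type II by Theorem \ref{thm-needle}. Put
\[
g=-S_\theta/S,\qquad q=S_z,\qquad Z=-S_{zz}/S,\qquad P=(S_{\theta\theta}+S)/S=1-g_\theta+g^2 .
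\]
The function $g$ vanishes at $\theta=0$ and $\theta=\pi/k$. Since $P>0$, we have $g\le\tan\theta$ on $[0,\pi/k]$. Define
\[
\cT_0=\frac{S}{\alpha|S_t|}\p_t-\frac1Z\Big(\p_{zz}+\frac{2q}S\p_z\Big)-\frac1P\big(\p_{\theta\theta}-2g\p_\theta\big)+\frac{sSq}{1+q^2}\p_z .
\]
Differentiating the logarithm of \eqref{eq-S} in $\theta$ and in $z$ gives
\begin{equation}\label{eq-g}
\cT g:=\cT_0g-\Big(\frac1\alpha-\frac{sq^2}{1+q^2}\Big)g=0,\qquad
\cT_0q=2q+\frac{q+2gq_\theta}P .
\end{equation}

\begin{lemma}[Barrier]\label{lem-barrier}
Under the hypotheses of Theorem \ref{thm-surfaces}(a), there are $t_0<T$ and $q_0,\delta_0>0$ such that $g\ge\frac12\delta_0\sin k\theta$ wherever $t\ge t_0$, $|q|\le q_0/4$ and $0\le\theta\le\pi/k$.
\end{lemma}

\begin{proof}
The derivative of $H$ along rotations about the axis equals $|y|S_\theta$. It solves the linearized flow on $\Sp^2$ and vanishes on the boundary of the lune $0\le\theta\le\pi/k$. The strong maximum principle gives $g>0$ for $t>0$ and $0<\theta<\pi/k$. By Hopf's lemma, $g_\theta\ne0$ at $\theta=0$ and $\theta=\pi/k$.

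Choose $q_0$ so small that $\kappa:=\frac1\alpha-k^2-sq_0^2>0$ and that, by \eqref{eq-slope},
\[
S|S_{zz}|\le C(q^2+R^{-2})\qquad\text{where }|q|\le q_0 .
\]
Let $q_1\le q_0/4$ be chosen below, and take $t_0\ge T/2$ such that $R\ge1/q_1$ on $[t_0,T)$. On the set where $m:=\sqrt{q^2+q_1^2}/q_0\le1$, put
\[
\chi(q)=1-m,\qquad\underline g=\delta_0\,\chi(q)\sin k\theta .
\]
On each interval $[t_0,t_1]$ this set is compact and avoids the tips. For small $\delta_0$ we have $g\ge\underline g$ at $t_0$. This inequality also holds where $m=1$ and where $\theta\in\{0,\pi/k\}$.

Suppose that it fails at some time in $[t_0,t_1]$. For large $N$, at a negative minimum of $e^{-Nt}(g-\underline g)$ we have $\cT(g-\underline g)<0$, that is, $\cT\underline g>0$. At this point $0\le g\le\underline g$, and the spatial gradients of $g$ and $\underline g$ agree. Therefore
\[
q_\theta=-Sg_z-qg=-\delta_0\chi'SS_{zz}\sin k\theta-qg=O(\delta_0\sin k\theta),\qquad P=1+O(\delta_0).
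\]
The constants in $O(\cdot)$ depend on $k$, $q_0$ and $q_1$, but not on $t_1$. We have $\chi'=-q/(q_0^2m)$, $\chi''=-q_1^2/(q_0^4m^3)$ and $q_z^2/Z=S|S_{zz}|\le Cq_0^2m^2$. So \eqref{eq-g} gives
\[
\cT_0\chi=\chi'\,\cT_0q-\chi''\Big(\frac{q_z^2}Z+\frac{q_\theta^2}P\Big)
\le\frac{-3q^2+Cq_1^2}{q_0^2m}+O(\delta_0)\le-3m+C\frac{q_1}{q_0}+O(\delta_0).
\]
The terms of $\cT\underline g$ which contain $\cos k\theta$ carry a factor $g$ or $q_\theta$. Hence
\[
\frac{\cT\underline g}{\delta_0\sin k\theta}\le-3m-\kappa(1-m)+C\frac{q_1}{q_0}+O(\delta_0).
\]
This is negative if first $q_1$ and then $\delta_0$ are chosen small, a contradiction. So $g\ge\underline g$, and $\chi\ge\frac12$ where $|q|\le q_0/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-surfaces}]
{\bf Step 1.} For $a>1$, let $h_a$ be the periodic solution of $h''+h=h^{1-1/\alpha}$ with $h(0)=a$ and $h'(0)=0$, and let $\Theta(a)$ be its half-period. The function $g_a=-h_a'/h_a$ is positive on $(0,\Theta(a))$, vanishes at both ends, and solves
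\begin{equation}\label{eq-arch}
\frac{g''-2gg'}{1-g'+g^2}+\frac g\alpha=0 .
\end{equation}
We call its translates \emph{arches}. As $a\to1$ we have $g_a\to0$ and $\Theta\to\pi\sqrt\alpha$. As $a\to\infty$ we have $g_a\to\tan$ locally uniformly on $[0,\frac\pi2)$, and $\liminf\Theta\ge\frac\pi2$.

By the classification in \cite{And03}, the equation $\Theta(a)=\pi/k$ has exactly one solution $a_*$ if $\alpha<k^{-2}$, and none otherwise. In the latter case put $a_*=1$ and $g_1=0$. By continuity, $\Theta<\pi/k$ on $(1,a_*)$ and $\Theta>\pi/k$ on $(a_*,\infty)$.

{\bf Step 2.} Let $\cG$ be the set of limits of $g(z_i,\cdot,t_i)$ along sequences with $t_i\to T$ and $\lambda R\to\infty$. It is compact in $C^\infty$. We claim that $\cG=\{g_{a_*}\}$.

Pass to the limit in \eqref{eq-g} in natural units. Each element of $\cG$ then becomes the central slice of a solution on a backward parabolic cylinder, all of whose slices belong to $\cG$. The terms containing $s$ disappear by \eqref{eq-slope}, so the arches solve the limit equation. The strong maximum principle therefore has the following consequence. If an arch lies on one side of all elements of $\cG$ on an open interval and touches one of them there, then the two coincide on that interval.

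For $a>a_*$, let $\theta_a=\frac12\min\{\Theta(a)-\frac\pi k,\frac\pi2-\frac\pi k\}$. The arch $g_a(\theta+\theta_a)$ is positive on $[0,\pi/k]$. For large $a$ it exceeds $\tan\theta$, and hence all elements of $\cG$. Now decrease $a$. A first contact cannot occur at an endpoint, where the elements of $\cG$ vanish. It cannot occur in the interior either, because coincidence would extend to the endpoints. Letting $a\to a_*$, we get $g\le g_{a_*}$ for all $g\in\cG$.

In case (b) this says that $g\le0$. Applying it to the needle rotated by $\pi/k$ gives $g\ge0$.

In case (a), Lemma \ref{lem-barrier} gives $g\ge\frac12\delta_0\sin k\theta$ for all $g\in\cG$. For $a<a_*$, center the arch of length $\Theta(a)$ in $(0,\pi/k)$. For $a$ near $1$ it lies below all elements of $\cG$. Now increase $a$. The arch vanishes at its endpoints, where the elements of $\cG$ are positive, so again no contact occurs. Thus $g\ge g_{a_*}$. This proves the claim, and with it the convergence of the slices.

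{\bf Step 3.} In case (a), Step 2 shows that $e\to0$ as $t\to T$ and $\lambda R\to\infty$, with $\Gamma=\Gamma_k$. By Proposition \ref{prop-neck}(a), every subsequential limit in Theorem \ref{thm-needle} satisfies $V=v_\Gamma+o(|y|^p)$. Equivalently, its blow-down is $u_\Gamma$. By Lemmas \ref{lem-shrinkers}(b) and \ref{lem-unique}, there is only one such translator. We call it $\Sigma_k$, and the rescaled tips converge to it.

In case (b), consider a subsequential limit. It is a translating solution $S(z-t,\theta)$ of \eqref{eq-S} with $q>0$. Its function $g$ tends to zero uniformly at large heights, by Step 2. It also tends to zero at the tip, which is umbilic by symmetry. We lower the arches $g_a(\theta+\theta_a)$ as in Step 2. A first contact with $a>1$ would occur at an interior point. There \eqref{eq-g} and \eqref{eq-arch} give
\[
0=\cT g\ge\frac{sq^2}{1+q^2}\,g>0,
\]
which is impossible. Hence $g\le0$, and likewise $g\ge0$. So every limit is the bowl.
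\end{proof}

\appendix

\section{Interior regularity estimate}\label{sec-appendix}

We prove parts (b) and (c) of Lemma \ref{lem-smooth}. Near the point in question, let $v$ denote either $v_\lambda$ or the restriction of $\tilde H$ to a tangent hyperplane of $\Sp^n$. On a cylinder $B_r(y_0)\times[-r,0]$ of definite size, it solves
\[
(-v_t)^{1/\alpha}\det D^2v=F(y).
\]
Here $F\approx1$ has bounded derivatives, $-v_t\approx1$ and $|Dv|\le C$. Let $\ell$ be the tangent plane of $v(\cdot,0)$ at $y_0$.

{\bf Step 1.} We claim that $v(\cdot,0)\ge\ell+c$ on $\p B_r(y_0)$. Otherwise, a limit of such functions agrees with a supporting plane along a segment. We use Caffarelli's theorem \cite{Caf1}: if the Monge--Amp\`ere measure of a convex function has a density between two positive constants on an open set, then a contact set with more than one point has no extreme point in that open set.

If $\lambda\to0$ along the sequence, the limit of $v_\lambda$ is entire, and it is superlinear by Lemma \ref{lem-smooth}(a). Its density is locally bounded above and below away from $0$. The contact set is compact, so it has an extreme point other than $0$. This is a contradiction.

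In the remaining cases we pass to a limit of $\tilde H(\cdot,0)$. This is the support function of a body with interior points, and its density is locally bounded above and below away from the two poles. The contact set is a normal cone. It contains no line and is not a ray. So it has two extreme rays which are not opposite, and one of them is not a pole. This is again a contradiction.

{\bf Step 2.} We apply Pogorelov's estimate in the parabolic form of \cite{GH}. For small $c$, put $\phi=\ell+c-v$. By Step 1 and $-v_t\approx1$, the set $\{\phi>0\}$ stays away from the parabolic boundary of the cylinder. The operator $\cL=v^{ij}\p_{ij}+(\alpha v_t)^{-1}\p_t$ satisfies
\[
\cL v=n+\tfrac1\alpha,\qquad\cL v_1=(\log F)_1,\qquad\cL v_{11}\ge v^{ik}v^{jl}v_{1ij}v_{1kl}+(\log F)_{11}.
\]
Consider a maximum point of $\log\phi+\log v_{11}+\frac12v_1^2$ on $\{\phi>0\}$. After a shear which preserves $\p_1$ and a rotation of the other variables, $D^2v$ is diagonal there. Then $\phi_i/\phi=-v_{11i}/v_{11}$ for $i>1$, and
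\[
0\ge\cL\big(\log\phi+\log v_{11}+\tfrac12v_1^2\big)\ge v_{11}-C-\frac C\phi-\frac C{\phi^2v_{11}} .
\]
Thus $\phi v_{11}\le C$, and the same holds in every direction. With the equation, this gives $c\le D^2v\le C$ on a smaller cylinder of definite size. There the equation $v_t=-(F/\det D^2v)^\alpha$ is uniformly parabolic and concave in $D^2v$. The Evans--Krylov and Schauder estimates \cite{Lie} bound all higher derivatives. \qed

\end{document}
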